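# Graphs of maximum degree four have bounded slope number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree at most four has a straight-line drawing whose edges use a bounded number of slopes. This answers a question of Dujmović, Suderman and Wood. The slope number was known to be bounded for maximum degree three and unbounded for maximum degree five.

## 1. Introduction

A *drawing* of a finite simple graph maps its vertices to distinct points of the plane, so that the segment representing an edge contains no vertex other than its ends. Edges may cross. The *slope number*, introduced by Wade and Chu [13], is the least number of edge slopes in a drawing.

Dujmović, Suderman and Wood asked in 2004 whether the slope number is bounded in terms of the maximum degree Δ. The known results are as follows.

- For Δ ≥ 5 it is unbounded, by Pach and Pálvölgyi [12] and by Barát, Matoušek and Wood [3]. Already for Δ = 5, an n-vertex graph may need $n^{1/6-o(1)}$ slopes [12].
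- For Δ = 3, five slopes suffice (Keszegh, Pach, Pálvölgyi and Tóth [8]). Mukkamala and Szegedy [11] reduced this to four for connected graphs, and Mukkamala and Pálvölgyi [10] did so for all graphs.
- For Δ = 4, the known upper bounds concern restricted classes, such as planar graphs [7] and graphs of bounded bandwidth or treewidth [4].

The case Δ = 4 is Open Problem 1 of [4], and is called the main remaining question in [10]. To my knowledge it has remained open.

**Theorem.** *There is an absolute constant $k_0$ such that every graph of maximum degree at most four has a drawing with at most $k_0$ slopes.*

Thus the slope number is bounded on graphs of maximum degree Δ exactly when Δ ≤ 4. Our constant is very large, and the set of slopes may depend on the graph.

**Method.** We use the idea by which Bakhajian and Feldheim [2], extending Alon and Feldheim [1], draw outerplanar graphs with thirteen edge lengths. One assigns boundedly many *types* and attaches a variable to each. The types are chosen so that no vertex–edge incidence holds identically in these variables. A generic evaluation is then a drawing.

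A 4-regular graph presents a new obstacle: its $2n$ slope equations leave no freedom. We create freedom by drawing certain subdivisions of $K_4$ with straight sides, which makes one equation in each redundant. Sections 3–5 show that this produces enough freedom everywhere. Section 6 constructs a degenerate configuration with few slopes. Section 7 perturbs it using boundedly many variables.

The linear algebra is that of parallel redrawings [14], and Lemma 5 is an instance of the truncation principle of Lovász and Yemini [9]. The ball growing in Section 4 is in the spirit of [6]. The use of small grids in Section 6 is in the spirit of [5].

**Conventions.** The letters $c,C$ denote positive absolute constants that may change from line to line. "Bounded" means bounded by such a constant. Distances, diameters and balls are taken in $G$ unless stated otherwise. A $TK_4$ is a subdivision of $K_4$, and $|\Gamma|$ is the number of vertices of $\Gamma$.

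We use these standard facts.

- **Grid lemma.** A nonzero polynomial of degree less than $d$ in some variable stays nonzero when that variable is replaced by a suitable element of any given $d$-element set.
- **Series-parallel graphs.** A $TK_4$-free graph on $n\ge3$ vertices is a spanning subgraph of a 2-tree. For any $M$, deleting at most $3n/M$ vertices leaves components with at most $M$ vertices.
- **Rado's theorem.** Generic vectors chosen from subspaces $V_1,\dots,V_n$, one from each, span a space of dimension $\min_J(\dim\sum_{i\in J}V_i+n-|J|)$.
- **Edmonds' theorem.** If every subfamily $A$ of a family of vectors has rank at least $|A|/k$, then the family splits into $k$ independent subfamilies.
- **Local lemma.** Consider finitely many events $E$ determined by independent variables, with numbers $x_E\in(0,1)$. Suppose $\Pr(E)\le x_E\prod(1-x_{E'})$ for every $E$, where the product is over the other events sharing a variable with $E$. Then all the events can be avoided simultaneously.

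## 2. Strips

An *$s$-strip* is a graph on $u_1,\dots,u_s$ with the edges $u_iu_j$ for $1\le|i-j|\le2$. If a graph of maximum degree four contains an $s$-strip, then $u_3,\dots,u_{s-2}$ have no further edges.

**Lemma 1.** *It suffices to prove the theorem for 4-regular graphs containing no 100-strip.*

*Proof.* Passing to a supergraph, assume that $G$ is 4-regular. To *shorten* an $s$-strip with $s\ge8$, replace it by the 8-strip on $u_1,\dots,u_4,u_{s-3},\dots,u_s$. The graph stays simple and 4-regular. Shorten a family of vertex-disjoint strips, chosen so that the resulting graph $G'$ is as small as possible.

Suppose that $G'$ contains a strip $w_1,\dots,w_{100}$. Away from its ends, the only triangles are triples of consecutive vertices. So a shortened strip that meets $\{w_{45},\dots,w_{55}\}$ is an interval of the $w_i$, in the natural or the reverse order. Add all such intervals to $\{w_{45},\dots,w_{55}\}$. The result comes from a single strip of $G$, and shortening that strip instead gives a smaller graph. Hence $G'$ has no 100-strip.

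Take a drawing of $G'$ with boundedly many slopes. The *core* $u_3,u_4,u_{s-3},u_{s-2}$ of a shortened strip consists of two nondegenerate triangles sharing an edge. Its five slopes determine it up to a map $\psi(z)=\mu z+\zeta$ with $\mu\ne0$. So each core is the image under such a map of one of boundedly many *models*.

Let $z_1,\dots,z_n$ be the vertices deleted from this strip, in order. The type of $z_i$ records the model, $i \bmod 3$, and whether $i\le n/2$. Place $z_i$ at
$$\psi\big(o+2^{-j}\xi_{\rm type}\big),\qquad j=\min(i,n+1-i).$$
The points $o$ and $\xi_{\rm type}$ are shared by all strips. Their coordinates are algebraically independent over those of the drawing and the models. Only boundedly many new slopes arise, and comparing coefficients shows that all vertices are distinct.

Suppose that a vertex $v$ is collinear with an edge $xy$ not containing it, and that one of the three vertices is new. No type can occur exactly once among them, and adjacent new vertices have different types. So we may assume that $y$ is an old vertex in the core of $x$, and that
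$$x=\psi(o+2^{-j}\xi),\qquad v=\psi'(o+2^{-j'}\xi).$$
Collinearity for generic $\xi$ gives $2^j(\psi^{-1}y-o)=2^{j'}(\psi'^{-1}y-o)$. Hence $j=j'$, and $y$ belongs to both cores. Since the cores are disjoint, this forces $v=x$, a contradiction. ∎

**Lemma 2.** *Let $J$ have maximum degree at most four and contain no $TK_4$ and no 205-strip. Then $|J|\le C\sum_v(4-\deg_Jv)$.*

*Proof.* Let $d$ be the sum, and assume $|J|\ge3$. Complete $J$ to a 2-tree by adding $d/2-3$ edges. The 2-tree is built from an edge by attaching $|J|-2$ triangles, one at a time.

Call a triangle bad if it uses an added edge. An added edge is created by at most one triangle, and it is the base of at most four triangles whose other two edges lie in $J$. So at most $5d/2$ triangles are bad.

Each good triangle either attaches to an earlier good triangle or starts a new group. A group starts at the initial edge or at an edge created by a bad triangle. So there are at most $1+5d$ groups.

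Each group is a 2-tree of maximum degree at most four. By induction, such a 2-tree is a strip, or $K_{1,1,3}$, or a triangle with a triangle attached to each side; the last two cannot be extended. Hence the groups have bounded size. ∎

From now on, $G$ is 4-regular and contains no 100-strip.

## 3. Frames

A $TK_4$ has four *corners*, joined by six paths called *sides*. Its other vertices are *sliders*. An *ear* of a subgraph $\Gamma$ is a path that has its two ends in $\Gamma$, but no other vertex and no edge in $\Gamma$.

**Lemma 3.** *Let $\Gamma$ be a $TK_4$ in a graph $J$ of maximum degree at most four, and let $\Lambda\ge0$. Suppose that for every ear $E$, of length $\ell$ say, every $TK_4$ in $\Gamma\cup E$ has at least $|\Gamma|-\Lambda\ell$ vertices.*

*Then there are at most eight vertices ("marks"), including the corners, that cut $\Gamma$ into at most ten paths ("arcs") with the following property. For an arc $\alpha$, let $h_\alpha(x)$ be the distance along $\alpha$ from $x$ to its nearer end, and put $h_\alpha=0$ on the rest of $\Gamma$. Then*
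$$|h_\alpha(x)-h_\alpha(y)|\le6(\Lambda+1)\operatorname{dist}_J(x,y)\qquad(x,y\in\Gamma).$$

*Proof.* Let an ear of length $\ell$ join sliders $x$ and $y$. After adding the ear, we can delete any one of the following paths and keep a $TK_4$.

- If $x,y$ lie on one side, delete the subpath between them.
- If their sides share a corner, delete the subpath from $x$, or from $y$, to that corner.
- If their sides are opposite, we have a subdivided $K_{3,3}$. Delete any one of its nine paths.

Each such path has length at most $(\Lambda+1)\ell$. Hence $\operatorname{dist}_\Gamma(x,y)\le3(\Lambda+1)\ell$.

Mark the corners. For each corner $a$ that is joined by an ear to a slider, also mark the end $y_a$ of a shortest such ear. All ears from $a$ begin with the same edge. So if an ear of length $\ell$ joins $a$ to a slider $y\ne y_a$, then an ear of length at most $2\ell$ joins $y$ to $y_a$. Hence $h_\alpha(y)\le6(\Lambda+1)\ell$.

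The required inequality therefore holds across every ear and every edge of $\Gamma$. Every path between vertices of $\Gamma$ decomposes into ears and edges of $\Gamma$. ∎

Applying the lemma with $\Lambda=0$ to a smallest $TK_4$ gives the following.

**(F0)** If a connected subgraph of $G$ has radius $r$ in its own metric and contains a $TK_4$, then it contains one with at most $250r$ vertices.

### Choosing the frames

Let $\varepsilon\in(0,1)$ be a small absolute constant, to be fixed in Section 4. We choose disjoint copies of $TK_4$, called *frames*, one at a time. Let $d(v)\in[0,\infty]$ be the distance from $v$ to the frames already chosen. Call a $TK_4$ $\Gamma$ *admissible* if
$$\sum_{v\in\Gamma}1/d(v)\le1/\varepsilon .$$
Choose an admissible one with the fewest vertices, and repeat until none is admissible. The sizes of the frames are nondecreasing. The frames have the following properties.

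**(F1)** Every $TK_4$ with $n$ vertices has a vertex within distance $\varepsilon n$ of a frame with at most $n$ vertices.

Indeed, it is inadmissible once all such frames have been chosen. In particular, every component of $G$ contains a frame.

**(F2)** Distinct frames satisfy $\operatorname{dist}(\Gamma,\Gamma')\ge e^{-1/\varepsilon}\max(|\Gamma|,|\Gamma'|)$.

Indeed, if $\Gamma$ is at distance $d$ from the earlier frames, then $1/\varepsilon\ge\sum_{0\le j<|\Gamma|}1/(d+j)\ge\ln(|\Gamma|/d)$.

**(F3)** Lemma 3 applies to each frame, with $J=G$ and $\Lambda=2(1+e^{1/\varepsilon})$.

Otherwise some ear of length $\ell<|\Gamma|/\Lambda\le d/2$ gives a smaller $TK_4$ that omits more than $\Lambda\ell$ vertices of $\Gamma$. The ear adds at most $2\ell/d$ to the sum. The omitted vertices remove at least $\Lambda\ell/(d+|\Gamma|)\ge2\ell/d$. So the smaller $TK_4$ was admissible, a contradiction.

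**(F4)** An ear of length $\ell$ with both ends on one side of a frame $\Gamma$ is at least as long as the subpath between its ends, provided that $\ell=1$ or $|\Gamma|\ge C\ell^2$. In particular, sides are induced paths.

Otherwise, replace the subpath by the ear. If $\ell=1$, this only deletes vertices. In general it adds $\ell-1$ vertices and deletes at least $\ell$ vertices within distance $\ell$ of an end $x$ of the ear. By (F2) we have $d(x)\ge2\ell^2$, so the sum does not increase. This again contradicts minimality.

Fix marks and arcs on every frame. Properties (F2) and (F3) give:

**(F5)** A set of diameter at most $r$ that meets two different arcs, of the same frame or of different frames, is within distance $Cr$ of a mark of one of these frames.

### Weights

Define the 1-Lipschitz function
$$\rho(v)=\min_\Gamma\big(\operatorname{dist}(v,\Gamma)+|\Gamma|\big),$$
where $\Gamma$ ranges over the frames. By (F2), $c|\Gamma|\le\rho\le|\Gamma|$ on a frame $\Gamma$. By (F1), $\rho\le3n$ on any $TK_4$ with $n$ vertices.

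A simultaneous breadth-first search from all frames partitions $V(G)$ into *cells*, one for each frame. For $v$ in the cell of $\Gamma$, put
$$w(v)=4^{-\operatorname{dist}(v,\Gamma)}/|\Gamma| .$$
Each cell has total weight at most $\sum_j(3/4)^j=4$. By (F2), $|\Gamma|\le C\rho(v)$, so
$$w(v)\ge c\,4^{-\operatorname{dist}(v,\Gamma)}/\rho(v)\ge e^{-C\rho(v)}.\tag{1}$$

Edges outside the frames are *free*. They form a spanning subgraph $R$ in which corners have degree 1, sliders have degree 2, and all other vertices have degree 4.

Let $F$ be a set of free edges, and let $g(F)$ be the number of frames it meets. Add all corners of these frames to $V(F)$ to obtain $V^+(F)$. The *pieces* of $F$ are the components of the graph $(V^+(F),F)$. Put
$$\delta(F)=\sum_{v\in V^+(F)}(\deg_Rv-\deg_Fv),\qquad S(F)=g(F)+\delta(F).$$
From a vertex of $V(F)$, follow the search path towards its frame. Either we reach the frame along edges of $F$, or we meet a vertex that contributes to $\delta(F)$. Hence
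$$V(F)\text{ meets at most }S(F)\text{ cells, and }\ w(V(F))\le4S(F).\tag{2}$$

## 4. A growth lemma

Let $K$ be a connected subgraph of $R$. For $U\subseteq V(K)$, let $\partial U$ be the set of edges of $K$ with exactly one end in $U$. Put
$$\delta_K(U)=\sum_{v\in U}(\deg_Rv-\deg_Kv),\qquad \delta_K=\delta_K(V(K)).$$
Let $M$ be a constant to be fixed below. Call $K$ *firm* if every set $U$ with $|U|\le M$ and $K[U]$ connected satisfies
$$\delta_K(U)\le4|\partial U|+4\,\#\{\text{corners in }U\}+3000.$$

**Lemma 4.** *For suitable $M$ and $\varepsilon$ the following holds. If $K$ is firm and $|K|>M$, then for every $x\in K$ there is $r\ge\rho(x)$ with $w(K\cap\operatorname{Ball}(x,r))\ge cr$.*

*Proof.* Call $v$ *remote* if $\rho(v)\ge\rho_0$, where $\rho_0$ is large in terms of $M$ and $\varepsilon$.

**Step 1.** *If $U$ consists of at most $M$ remote vertices and $K[U]$ is connected, then $|U|\le C_1|\partial U|$. Here $C_1$ does not depend on $M$ or $\varepsilon$.*

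By (F2), $U$ meets at most one frame $\Gamma$. If it meets none, take $J=K[U]$ and $T=\emptyset$ in what follows.

Otherwise $|\Gamma|\ge\rho_0$. Split each arc $\alpha$ into two halves at a vertex where $h_\alpha$ is largest. In each half, take the minimal subpath containing all its vertices from $U$, and add these at most 20 subpaths to $K[U]$. By (F3), the size of the resulting connected graph is bounded in terms of $M$ and $\varepsilon$. Since $U$ is remote, this graph contains no $TK_4$.

Suppress the vertices outside $U$, which have degree two. This gives a $TK_4$-free graph $J$ on $U$, which is simple because sides are induced. It has free edges and frame edges. Call a frame edge *long* if it represents a path of length at least two. Since $K$ is firm and $|\partial U|\ge1$,
$$\sum_{v\in U}(4-\deg_Jv)\le\delta_K(U)+|\partial U|+40\le3061\,|\partial U|.$$

Let $T$ consist of the corners of $\Gamma$ and the ends of its chords (ears of length one). If a chord joins two sliders, then each of them is adjacent in $\Gamma$ to a corner. Otherwise the proof of Lemma 3 would give a $TK_4$ on a proper subset of $V(\Gamma)$, and it would have been admissible. Hence $|T|\le4+4+12=20$. By Lemma 2, it now suffices to show that $J-T$ contains no strip $u_1,\dots,u_{205}$.

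Suppose it does. A slider among $u_3,\dots,u_{203}$ has two frame neighbours in the strip, and these are nonadjacent. Its other two neighbours lie outside $\Gamma$. Since $G$ has no 100-strip, there is a long edge $u_iu_j$ with $3\le i<j\le203$. Take one with $i$ minimal.

If $j=i+1$, the next frame vertex is $u_{i+3}$. The ear $u_iu_{i+2}u_{i+3}$ then contradicts (F4). So $j=i+2$.

Suppose the frame runs through $u_i,u_{i+2},\dots,u_l$, where $i+2\le l\le203$. The skipped vertices lie outside $\Gamma$.

- If the frame continues to $u_{l+1}$, the ear $u_iu_{i+1}u_{i+3}\cdots u_{l+1}$ contradicts (F4).
- If it continues to $u_{l+2}$ by a long edge, the ear $u_iu_{i+1}u_{i+3}\cdots u_{l+1}u_{l+2}$ contradicts (F4).

So it continues to $u_{l+2}$ by an edge of $G$. By induction, both $u_3,\dots,u_i$ and $u_{i+1},\dots,u_{203}$ are strips of $G$. One of them has at least 100 vertices, a contradiction.

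**Step 2.** *For a suitable $M$ there is $\eta\in(0,1)$, with both independent of $\varepsilon$, such that $|\partial U|\ge\eta|U|$ whenever $U$ is remote and $K[U]$ is $TK_4$-free.*

Delete at most $3|U|/M$ vertices to leave components of size at most $M$. Step 1 gives
$$(1-3/M)|U|\le C_1\big(|\partial U|+12|U|/M\big).$$
Now fix $M$ large.

**Step 3.** Grow balls about $x$ in the metric of $K$. Let $Y$ be the first one with $|\partial Y|<\eta|Y|/4$, and let $r\ge1$ be its radius. Then
$$(1+\eta/16)^r\le|Y|\le5^r.$$
Let $C_2$ be large in terms of $\eta$ alone. Let $Z$ consist of the vertices of $Y$ that are not remote, together with those within distance $\varepsilon C_2r$ of a frame of size at most $C_2r$.

We claim that $|\partial U|\ge\eta|U|/2$ for all $U\subseteq Y\setminus Z$, and use induction on $|U|$. Grow a ball $U'$ inside $K[U]$ until it sends fewer than $\eta|U'|/4$ edges to $U\setminus U'$. Its radius is at most $r\ln5/\ln(1+\eta/16)$. If $K[U']$ contained a $TK_4$, then by (F0) and (F1) it would meet $Z$. So Step 2 applies to $U'$, and
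$$|\partial U|\ge|\partial(U\setminus U')|+|\partial U'|-\eta|U'|/2\ge\eta|U|/2 .$$

Taking $U=Y\setminus Z$ gives $\eta(|Y|-|Z|)/2\le|\partial Y|+4|Z|$, so $|Z|\ge\eta|Y|/20$. Now fix $\varepsilon$ so that $4^{\varepsilon C_2}\le(1+\eta/16)^{1/2}$. By (1),
$$w(Y)\ge c\,|Z|\,4^{-\varepsilon C_2r}/r\ge c\,(1+\eta/16)^{r/2}/r\ge cr .$$
Also $\rho(x)\le Cr$, because $Z\neq\emptyset$. Enlarging $r$ by a constant factor finishes the proof. ∎

We will combine Lemma 4 with the following observation.

**Covering principle.** Suppose that a connected subgraph $H$ is covered by balls $\operatorname{Ball}(x,r_x)$ with $r_x\ge1$, and that a vertex set $Y$ satisfies $w(Y\cap\operatorname{Ball}(x,r_x))\ge cr_x$ for each of them. Then $w(Y)\ge c'\operatorname{diam}H$.

To see this, choose disjoint balls greedily by decreasing radius. Their threefold enlargements cover $H$, so their radii sum to at least $\operatorname{diam}(H)/7$.

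In particular, we can fix a constant $D_1>M$ such that
$$\text{every firm graph of diameter greater than }D_1\text{ has weight at least }12000.\tag{3}$$

## 5. Degrees of freedom

A *template* is a set of four labelled points whose six connecting lines have distinct finite slopes. Assign a template to each frame. We require that two frames get templates with no common slope if they are within distance $D_1$ of each other, or both within $D_1$ of a third frame. By (F2) this conflict graph has bounded degree, so boundedly many templates suffice.

Let $X$ be the vector space of configurations $q\in(\mathbb R^2)^{V(G)}$ with the following two properties.

- The corners of each frame are the image of its template under a map $z\mapsto\mu z+\zeta$, where $\mu\in\mathbb R$ may be zero.
- Each slider lies on the *line* of its side. This is the line through the two corners of the side with the slope prescribed by the template.

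As coordinates on $X$ we use $(\mu,\zeta)$ for each frame, the abscissa of each slider, and both coordinates of every other vertex. Thus a non-corner $v$ has $\deg_R(v)/2$ coordinates of its own.

For an oriented pair of vertices $f=uv$, write $q_f=q_u-q_v=(x_f(q),y_f(q))$. The equation saying that $f$ has slope $s$ is given by the *row*
$$L_f(s)=y_f-s\,x_f\in X^*.$$
For a set $F$ of free edges, put
$$\sigma(F)=\dim\operatorname{span}\{x_f,y_f:f\in F\}-|F|.$$
Call $F$ *independent* if the rows $L_f(y_f(p)/x_f(p))$, $f\in F$, are linearly independent for generic $p\in X$. A *circuit* is a minimal dependent set.

**Lemma 5.** *A nonempty independent set has $\sigma\ge1$. A circuit has $\sigma=0$.*

*Proof.* The rows vanish at $p$ and the $x_f$ do not. This gives the first claim.

For a circuit there is an identity $\sum_f\omega_f(p)\det(p_f,q_f)=0$, with nonzero rational functions $\omega_f$. Fix a generic $p$ and a vector $q$ in the kernel of the rows, so that $q_f=\theta_fp_f$ for some scalars $\theta_f$. Differentiating with respect to $p$ in a direction $p'\in X$ gives
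$$\sum_f\omega_f\theta_f\det(p'_f,p_f)=0 .$$
The linear relation on a circuit is unique up to scaling, so all the $\theta_f$ are equal. Hence the span of the $x_f,y_f$ has dimension exactly one more than the span of the rows. ∎

The next proposition strengthens the bound $\sigma\ge1$ to a linear one.

**Proposition 6.** *Every independent set $F$ satisfies $S(F)\le2000\,\sigma(F)$.*

*Proof.* Both sides are additive over the components of the union of $F$ with the frames it meets. So assume that this union is connected and that $F\neq\emptyset$.

Call a piece $K$ *wild* if $\delta_K\le2$ and $\operatorname{diam}K>D_1$. Wild pieces are firm. By (2) and (3), their number $u$ satisfies $u\le S/3000$.

The *lines of a piece* are the lines of its sliders. A piece is *loose* if it contains no corner. Note that $\delta_K$ has the parity of the number of corners in $K$.

Join two frames if some piece contains a corner of each. A *class* $O$ is a connected group of frames under this relation, together with the pieces containing their corners. Let $\gamma_O$ be its number of frames, and let $\delta_O$ be the sum of $\delta_K$ over its pieces.

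**Step 1: a formula for $\sigma$.** The number of coordinates belonging to $V(F)$ and to the frames it meets is $|F|+g+\delta/2$. Hence $\sigma=g+\delta/2-z$, where $z$ is the dimension of the space of those values of the coordinates that collapse every piece to a point.

Let $Z_O$ be the space of frame parameters of $O$ for which corners in a common piece coincide. Inside $\prod_OZ_O$, impose for each piece the condition that its lines and corners have a common point. Let $\tau$ be the total rank of these conditions.

The point of a loose piece $K$ then has $d_K$ degrees of freedom. Here $d_K=2$ if $K$ has no lines, $d_K=0$ if it has two nonparallel lines, and $d_K=1$ otherwise. Putting $a_O=\gamma_O+\delta_O/2-\dim Z_O$, we obtain
$$\sigma=\sum_{K\text{ loose}}(\delta_K/2-d_K)+\sum_Oa_O+\tau.\tag{4}$$

**Step 2: loose pieces.** Let $K$ be a loose piece with $l$ lines. Its edge vectors depend only on the coordinates of its vertices and on the $l$ intercepts of its lines. They are also invariant under translation. Since $E(K)$ is independent,
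$$1\le\sigma(E(K))\le\delta_K/2+l-2.\tag{5}$$
So $d_K=2$ implies $\delta_K\ge6$. If $\delta_K\le2$ and $K$ is not wild, then $l\ge2$ and the lines are pairwise nonparallel, so $d_K=0$. Consequently $\delta_K/2-d_K\ge\delta_K/6$, except for a loss of at most 1 when $K$ is wild. Put $A=\sum_{K\text{ loose}}\delta_K$.

**Step 3: classes.** Consider the connected bipartite multigraph on the frames and pieces of $O$, with one edge for each corner. A piece with only one corner has $\delta_K\ge1$. So there are at most $2\gamma_O+\delta_O/2$ pieces, and the cycle rank $\nu$ of the multigraph is at least $\gamma_O+1-\delta_O/2$.

Add the frames in a connected order. The first has three parameters, and each later one adds at most one. Each frame raises the cycle rank by at most three. If it raises the cycle rank at all, it loses one further parameter, because two of its corners coincide or are already placed. Thus $\dim Z_O\le\gamma_O+2-\lceil\nu/3\rceil$, and
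$$a_O+2\ \ge\ \delta_O/2+\lceil\nu/3\rceil\ \ge\ (\gamma_O+\delta_O)/3.\tag{6}$$
Since $\delta_O$ is even, it follows that $a_O\ge-1$, with equality only if $\delta_O=0$ and $\gamma_O\le2$.

Call $O$ *negative* if $a_O=-1$ and $O$ has no wild piece. Then every corner of $O$ shares its piece with another corner.

A negative class cannot have two frames. If two corners of one frame share a piece, that frame collapses to a point, and then so does the other. If not, the corners of the two frames are matched in pairs, and both frames collapse because their templates have no common slope. Either way $a_O=0$.

So a negative class has one frame, which is collapsed to a point $P_O$. Call a line of one of its pieces *foreign* if it belongs to another frame. If there are $l$ foreign lines, the count that gave (5) now gives $1\le\sigma(E(O))\le l-1$. Hence $l\ge2$. The foreign lines of $O$ and its six own lines are pairwise nonparallel, by the choice of templates.

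**Step 4: if there are $n_-$ negative classes, then $\tau\ge\frac{83}{82}n_-$.** Set the parameters of all other classes to zero, and call their lines *fixed*. This can only lower the rank. Each point $P_O$ must lie on its foreign lines. Let each negative class retain 36 of these lines, or all of them if it has fewer.

Join two negative classes if one retains a line of the other. Different components of this graph involve disjoint variables. So consider one component, with $n$ classes. List them in a connected order, starting with a class that retains a fixed line if there is one.

Let $\beta_O\le42$ count the own or retained lines of $O$ that are fixed, or that are owned or retained by an earlier class. The rank of the conditions is at least $\sum\min(\beta_O,2)$. Also $\sum\beta_O$ equals the number of retained incidences, which is at least $2n$.

If some retained line is fixed, then every $\beta_O\ge1$, and the rank is at least $n+n/41$.

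Otherwise only the first class has $\beta_O=0$, and the rank is at least $n-1+n/41$. In this case the rank is also at least $n+1$:

- If no line was discarded, apply (4) and Lemma 5 to the edges of these $n$ classes.
- If some class retains 36 lines, then $n\ge7$. The sum of $\beta_O-1$ over all classes but the first is then at least $n+35\ge42$. So at least two classes have $\beta_O\ge2$.

Averaging the two bounds gives rank at least $n+n/82$, as required.

Put $a^+=\sum_O\max(a_O,0)$. Steps 2–4 and (4) give
$$\sigma+u\ge A/6+a^++\tau/83.\tag{7}$$

**Step 5: there are at most $1+2\tau+A+u$ classes.** Start from one class. Repeatedly take a piece that meets a frame of a class already reached, and that also meets frames of $j\ge1$ new classes. The conditions imposed so far allow the new classes to be translated freely. So the condition for this piece raises the rank by at least $j-1$.

If $j=1$, it still raises the rank, unless the piece is loose, its old lines are all parallel, and its new lines are all parallel. By (5), such a piece is wild or has $\delta_K>0$, so there are at most $A+u$ of them. Every other step raises the rank by at least $j/2$. This proves the claim.

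Finally, (6), Step 5, (7) and $\sigma\ge1$ give
$$S=A+\sum_O(\gamma_O+\delta_O)\le7A+3a^++12\tau+6u+6\le1002(\sigma+u).$$
Since $u\le S/3000$, the proposition follows. ∎

**Corollary 7.** *There is an absolute constant $m$ such that every circuit has at most $m$ edges.*

*Proof.* Deleting an edge from a circuit $\Phi$ leaves an independent set with $\sigma\le1$. Restoring the edge raises $S$ by at most 16, so $S(\Phi)\le2016$. Thus all pieces of $\Phi$ are firm, and by (2) and (3) they have bounded size.

At most 2016 pieces have $\delta_K>0$. A piece with $\delta_K=0$ that is not all of $\Phi$ is independent. By (5) it has a corner or at least three lines. By (F5) it then lies within bounded distance of a mark of one of the boundedly many frames that $\Phi$ meets. So the number of pieces is bounded as well. ∎

Fix a maximal independent set $I$ of free edges.

## 6. A base configuration

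Let $D$ be a parameter. Call a triple of distinct vertices *close* if it does not lie on one side of a frame and at least one of the following holds:

1. it has diameter at most $D$;
2. all three vertices are within distance $D$ of the set of marks of one frame;
3. two of the vertices are corners of a frame, and the third is within distance $D$ of that frame.

Below, $C_D$ denotes a constant depending only on $D$.

**Lemma 8.** *There is $p^0\in X$ with the following properties.*

- *Every edge $e$ has $x_e(p^0)\neq0$, and the slopes $s^0_e$ of the edges take at most $C_D$ values.*
- *The vertices of each side are distinct and appear in their path order along its line.*
- *No close triple is collinear.*
- *The rows $L_f(s^0_f)$, $f\in I$, are linearly independent.*

*Proof.* Let $\Pi(p)$ be the product of all the $x_e(p)$, the collinearity determinants of all close triples, and a nonzero maximal minor of the rows $x_f(p)y_f-y_f(p)x_f$ with $f\in I$. Three vertices not on a common side are generically noncollinear, so $\Pi$ is a nonzero polynomial on $X$. Its degree is at most $C_D$ in each coordinate of a non-corner, and at most $C_D|\Gamma|$ in each parameter of a frame $\Gamma$.

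By the grid lemma, we can keep $\Pi$ nonzero while fixing the map of each frame to be
$$\psi_\Gamma(z)=2^{-j}z+(j_1,j_2),$$
with integers $0\le j,j_1,j_2\le C_D|\Gamma|$. Write $\psi_\Gamma$ as a word, under composition, whose letters are the identity, the two unit translations, and $z\mapsto z/2$. Choose its length $n_\Gamma$ so that $|\Gamma|\le n_\Gamma\le C_D|\Gamma|$.

On the template of $\Gamma$, place the marks of each side in order and equally spaced. Each arc $\alpha$ then corresponds to a segment, with midpoint $o_\alpha$. Introduce a further letter $z\mapsto(z+o_\alpha)/2$ for each arc. Altogether there are boundedly many different letters.

For an integer $\Theta$ that is large in terms of $D$, define
$$t_\Gamma(v)=\min\big(n_\Gamma,\ \max(0,\,2n_\Gamma-\Theta\operatorname{dist}(v,\Gamma))\big),$$
$$\hat h_\alpha(v)=\max\Big(0,\ \max_{x\in\alpha}\big(h_\alpha(x)-\Theta\operatorname{dist}(v,x)\big)\Big).$$
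These functions are $\Theta$-Lipschitz; the second is McShane's extension formula. By (F2), at most one $t_\Gamma$ is positive at any vertex. If $\hat h_\alpha(v)>0$ for an arc of $\Gamma$, then $t_\Gamma(v)=n_\Gamma$. By (F3), $\hat h_\alpha=h_\alpha$ on $\Gamma$, and at most one $\hat h_\alpha$ is positive at any vertex.

Let $\varphi_v$ be the word consisting of the first $t_\Gamma(v)$ letters of $\psi_\Gamma$, followed by $\hat h_\alpha(v)$ copies of the letter of $\alpha$. If all these numbers vanish, $\varphi_v$ is the identity. The words of adjacent vertices agree except for suffixes of length at most $2\Theta$. So $\varphi_u^{-1}\varphi_v$ takes at most $C_D$ values as $uv$ ranges over the edges.

We put $p^0_v=\varphi_v(r_v)$, where $r_v$ is chosen as follows.

- For a corner, $r_v$ is its template point.
- For any other mark, $r_v$ lies on its template side, within a tenth of the spacing from its assigned position.
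- For an interior vertex of an arc $\alpha$, let $b$ be the template position of the nearer end, with ties broken arbitrarily. Take $r_v=o_\alpha+\theta(b-o_\alpha)$ with $1/2<\theta<1$.
- For a vertex outside the frames, $r_v$ lies in a fixed square grid.

In the third case, $\psi_\Gamma^{-1}(p^0_v)=o_\alpha+2^{-h_\alpha(v)}\theta(b-o_\alpha)$. So any such choices put every side in the correct order.

Only boundedly many intervals occur in this list. Fix $C_D$ points in each of them, and take the grid to have side $C_D$. By the grid lemma we can choose the $r_v$ from these finite sets so that $\Pi(p^0)\ne0$. Each edge $uv$ is parallel to $r_u-\varphi_u^{-1}\varphi_v(r_v)$, and this vector takes at most $C_D$ values. ∎

## 7. The polynomial drawing

### Types and bad pairs

A *typing* $\chi$ assigns a type to each edge of $I$. Take one variable $t_j$ for each type $j$, and put
$$s_f(t)=s_f^0+t_{\chi(f)},\qquad Q(t)=\{q\in X: L_f(s_f(t))(q)=0\text{ for all }f\in I\}.$$
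The rows are independent at $t=0$. So there is a rational function $p(t)\in Q(t)$, regular at $0$, with $p(0)=p^0$. For every edge $e$ of $G$, let $s_e(t)$ be its slope in $p(t)$.

Define $I_e\subseteq I$ as follows. If $e$ is a frame edge, $I_e=\emptyset$. If $e\in I$, then $I_e=\{e\}$. Otherwise, $I_e\cup\{e\}$ is the unique circuit in $I\cup\{e\}$. In every case $|I_e|\le m$.

In the last case, Lemma 5 shows that for small $t$ the equations of $I_e$ determine the edge vectors of the circuit up to a common scalar. This has two consequences, which also hold in the first two cases.

- Every $q\in Q(t)$ satisfies $L_e(s_e(t))(q)=0$.
- The slope $s_e(t)$ depends only on the slopes $s_f(t)$ with $f\in I_e$.

The form of this dependence is determined by the circuit as a graph, by the corners and sides to which its vertices belong, and by the templates involved. By Corollary 7 there are boundedly many possibilities. So, once $D$ is fixed, *a typing with boundedly many types gives boundedly many slopes $s_e(t)$*.

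A *pair* $\pi=(v,e)$ consists of an oriented edge $e=ab$ and a vertex $v\notin e$ such that $v,a,b$ do not lie on one side of a frame. Call the pair *bad* if $L_{av}(s_e(t))$ vanishes on $Q(t)$ for all small $t$. Equivalently,
$$L_{av}(s_e(t))=\sum_{f\in I}\omega_f(t)\,L_f(s_f(t))\tag{8}$$
for rational functions $\omega_f$. These functions are unique and regular at $0$. Our aim is a typing with boundedly many types and no bad pair.

Begin with a typing $\chi_1$ that has boundedly many types and gives different types to edges within distance $2M$ of each other. For a pair $\pi$ that is bad for $\chi_1$, let $F_\pi=\{f:\omega_f\not\equiv0\}$.

**Lemma 9.** *Suppose $D$ is sufficiently large, and let $\pi$ be bad for $\chi_1$. Then $\operatorname{dist}(a,v)\ge D$, the set $F_\pi$ is nonempty, and every $y\in V(F_\pi)$ satisfies*
$$w(V(F_\pi))\ge c\,\big(\operatorname{dist}(y,a)+\operatorname{dist}(y,v)+\rho(y)\big).$$
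*The constant $c$ does not depend on $D$.*

*Proof.* Write $F=F_\pi$. The triple $v,a,b$ is collinear in $p^0$, so it is not close. In particular, $\operatorname{dist}(a,v)\ge D$.

In this proof, a *part* is a component of the graph $(V(F)\cup\{a,v\},F)$. Let $H$ be the union of the parts and the frames they meet.

*The graph $H$ is connected.* A component of $H$ containing neither $a$ nor $v$ would give a dependence among the rows of $I$. A component containing only one of them could be translated, changing the left side of (8) but not the right.

*Every part $K$ is firm.* Let $K[U]$ be connected, with $|U|\le M$. Obtain $U_0$ from $U$ by removing $a$, $v$, the corners, and the ends of edges in $\partial U$. Let $X_0\subseteq X$ be the subspace on which all coordinates vanish except those of $U_0$. On $X_0$, identity (8) reads
$$\sum_{f\in E(K[U])}\omega_fL_f(s_f)=0 .$$
These edges have distinct types. Differentiating in $t_{\chi_1(f)}$ shows that on $X_0$ the functional $x_f$, and hence also $y_f$, lies in the span of these rows. So their kernel collapses $U$ to a point and has dimension at most two. Therefore
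$$\sum_{y\in U_0}\deg_R(y)/2\le|E(K[U])|+2 .$$
It follows that $\delta_K(U)\le4|U\setminus U_0|+4$, which gives firmness.

Call a part *major* if it has more than $M$ vertices or meets two frames.

*There is a major part.* Suppose not. Then $H$ contains exactly one frame $\Gamma$, and $v,a,b$ lie within distance $M+1$ of it. Since the triple is not close, some $z\in\{a,v\}$ is at distance at least $D$ from the marks of $\Gamma$. The part $K$ containing $z$ does not contain the other of $a,v$. By (F5), it meets $\Gamma$ only in interior vertices of one arc. Let $\ell$ be the line of that arc in $p^0$.

For $o\in\ell$, let $q$ equal $p^0-o$ on $K$ and zero elsewhere. Then $q\in X$, and at $t=0$ the right side of (8) vanishes on $q$. So $p^0_z-o$ is parallel to $e$ for every $o\in\ell$. Hence $v,a,b$ all lie on $\ell$ in $p^0$. One of them is not a vertex of the corresponding side. With the two corners of that side, it forms a collinear close triple, a contradiction.

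Since $H$ is connected, it follows that every frame in $H$ meets a major part, and every other part meets a frame. Each vertex $x$ of a major part has a radius $r_x\ge\rho(x)$ with
$$w(V(F)\cap\operatorname{Ball}(x,r_x))\ge cr_x.$$
For parts with more than $M$ vertices this is Lemma 4. For the other major parts, $\rho(x)$ is bounded by (F2), and (1) applies.

Recall that $\rho\ge c|\Gamma|$ on each frame $\Gamma$. So after enlargement by a constant factor these balls cover $H$. The covering principle gives $w(V(F))\ge c\operatorname{diam}H$. Finally, $\rho(y)\le r_x+\operatorname{diam}H\le Cw(V(F))$. ∎

### A sparse set meeting all the supports

Assign each free edge $f$ to the cell of an endpoint of largest weight. Let $\lambda_f$ be that weight divided by 1000. The $\lambda_f$ sum to at most $0.016$ in each cell. Put $W_\pi=\sum_{f\in F_\pi}\lambda_f$. By Lemma 9 and (1), every $f\in F_\pi$ satisfies
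$$W_\pi\ge c\big(D+\operatorname{dist}(f,a)+\operatorname{dist}(f,v)+\ln(1/\lambda_f)\big).$$
At most $C\cdot16^j$ pairs have both $a$ and $v$ within distance $j$ of $f$. So there is an integer constant $N\ge100$, independent of $D$, such that
$$\sum_{\pi:\,f\in F_\pi}e^{-NW_\pi/8}\le\lambda_f\qquad\text{for all }f\in I.\tag{9}$$
Fix an integer $k\ge m(1+e^{N/2})$. Then fix $D$ so large that $W_\pi\ge cD$ implies $k^m\le e^{NW_\pi/4}$.

**Lemma 10.** *There are a set $B\subseteq I$ with at most $N$ edges in each cell, and a colouring $\kappa:I\to\{1,\dots,k\}$, such that every set $F_\pi\cap B$ has more than $m$ colours.*

*Proof.* Independently, give each $f\in I$ a uniformly random colour and $N$ coins, each showing heads with probability $\lambda_f$. Let $B$ consist of the edges with at least one head. We avoid two kinds of events.

- For distinct $f,f'$ in one cell and $i\le N$: both $i$-th coins show heads. Give this event the number $x=2\lambda_f\lambda_{f'}$.
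- For a bad pair $\pi$: the set $F_\pi\cap B$ has at most $m$ colours. Give this event the number $x=e^{-NW_\pi/8}$.

Put $\theta=m/k$. By the choice of $k$, we have $\theta+(1-\theta)e^{-s}\le e^{-s/2}$ for $0\le s\le N$. So an event of the second kind has probability at most
$$k^m\prod_{f\in F_\pi}\big(\theta+(1-\theta)e^{-N\lambda_f}\big)\le k^me^{-NW_\pi/2}\le e^{-NW_\pi/4}.$$

By (9), the numbers $x$ of the events involving one given coin of $f$ sum to at most $1.032\lambda_f$. Those of the events involving any variable of $f$ sum to at most $(0.032N+1)\lambda_f\le N\lambda_f/16$.

Now use $1-x\ge e^{-2x}$ for $0\le x\le1/2$. The product in the local lemma is at least $1/2$ for an event of the first kind, and at least $e^{-NW_\pi/8}$ for one of the second kind. So the local lemma applies. ∎

### The final typing

By (2) and Proposition 6, every $F\subseteq I$ satisfies
$$|B\cap F|\le N\,S(F)\le N'\sigma(F),\qquad N'=2000N.$$

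For the moment, regard the slopes $s_f$, $f\in I$, as independent indeterminates. Let $A\subseteq B$. Apply Rado's theorem to the subspaces $\operatorname{span}(x_f,y_f)$, taken once for each $f\in I$ and a second time for each $f\in A$. It shows that the rows $L_f(s_f)$, $f\in I$, together with the functionals $x_f$, $f\in A$, have rank
$$|I|+\min_{F\subseteq I}\big(\sigma(F)+|A\setminus F|\big)\ \ge\ |I|+|A|/N' .$$
Apply Edmonds' theorem in the quotient by the span of the rows. It splits $B$ into sets $B_1,\dots,B_{N'}$ such that, for each $i$,
$$\{L_f(s_f):f\in I\}\cup\{x_f:f\in B_i\}\quad\text{is linearly independent.}\tag{10}$$

Choose a nonzero maximal minor for each $i$. The product of these minors has degree at most $N'$ in each $s_f$. By the grid lemma, it is nonzero at some point $s_f=s_f^0+n_f$ with all $n_f\in\{0,\dots,N'\}$.

Let $i(f)=i$ for $f\in B_i$, and $i(f)=0$ for $f\notin B$. Define
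$$\chi(f)=\big(\chi_1(f),\ \kappa(f),\ i(f),\ n_f\big).$$
This typing has boundedly many types. Because it records $n_f$, statement (10) remains true over $\mathbb R(t)$ after the substitution $s_f=s_f^0+t_{\chi(f)}$.

**Lemma 11.** *No pair is bad for $\chi$.*

*Proof.* Suppose that (8) holds for $\chi$ and $\pi=(v,e)$. Identifying variables shows that $\pi$ is also bad for $\chi_1$, and that $\omega_f\not\equiv0$ for all $f\in F_\pi$.

Since $|I_e|\le m$, Lemma 10 gives an edge $f_0\in F_\pi\cap B$ whose colour does not occur on $I_e$. Put $j=\chi(f_0)$. Then $s_e(t)$ does not depend on $t_j$. Differentiating (8) in $t_j$ gives
$$0=\sum_{f\in I}\frac{\partial\omega_f}{\partial t_j}\,L_f(s_f(t))-\sum_{f:\ \chi(f)=j}\omega_f\,x_f .$$
All edges of type $j$ lie in a single set $B_i$, and $\omega_{f_0}\not\equiv0$. This contradicts (10). ∎

**Proof of the Theorem.** Use the typing $\chi$, and choose a small generic $t$. By Lemma 11, for every pair $(v,e)$ with $e=ab$, the functional $L_{av}(s_e(t))$ is nonzero on $Q(t)$. Choose $q\in Q(t)$ near $p(t)$ and outside the kernels of these finitely many functionals.

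Since $q$ is near $p^0$, every edge has distinct ends, and the vertices of every side are strictly in order. Let $e$ be an edge and let $v\notin e$. If $v$ and $e$ lie on a common side, this order keeps $v$ off the closed segment of $e$. Otherwise $(v,e)$ is a pair, and $v$ does not even lie on the line of $e$.

The vertices are also distinct, because for $u\ne v$ there is an edge at $u$ that does not contain $v$. So $q$ is a drawing of $G$. Its slopes are the numbers $s_e(t)$, and these take boundedly many values. Lemma 1 completes the proof. ∎
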